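\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Sharp projection theorems for sets of directions that are regular up to logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\R{\mathbb{R}}
\newcommand\ubd{\overline{\dim}_{\rm B}}
\newcommand\lbd{\underline{\dim}_{\rm B}}
\newcommand\pkd{\dim_{\rm P}}
\newcommand\hdd{\dim_{\rm H}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\lambda$ be a measure on the Grassmannian $G(n,m)$ that is Ahlfors regular of codimension $\gamma<1$ up to powers of $\log(1/r)$. We find the best lower bound, in terms of dimension profiles, for the Hausdorff, box and packing dimensions of the projections of an arbitrary Borel set onto $\lambda$-almost all subspaces. A set of Hausdorff dimension $t\in[m-\gamma,m+\gamma]$ loses at most $(t-m+\gamma)^2/4\gamma$ of its dimension, and this is sharp. For example, a $1$-dimensional plane set has projections of dimension at least $(3+s)/4$ along such a set of directions of dimension $s>0$, where the theorem of Ren and Wang gives $(1+s)/2$. If the power of the logarithm is small there is no loss. The proofs use elementary information theory and Mann's theorem on sums of sets of integers.
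\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Let $1\le m<n$, and let $\pi_V$ be orthogonal projection of $\R^n$ onto $V\in G(n,m)$. By the theorems of Marstrand \cite{Mar} and Mattila \cite{Mat}, a Borel set $E$ satisfies $\hdd\pi_VE=\min\{\hdd E,m\}$ for almost all $V$. The box and packing dimensions of $\pi_VE$ are also almost surely constant \cite{FH,How}, and Falconer \cite{Fa} expressed their values through capacities. For $r,t>0$ and non-empty bounded $E$, put
$$\phi_r^t(x)=\min\{1,(r/|x|)^t\},\qquad \frac1{C_r^t(E)}=\min_\mu\iint\phi_r^t(x-x')\,d\mu(x)\,d\mu(x'),$$
where $\mu$ runs over the probability measures on $\overline E$. The \emph{dimension profiles} $\lbd^tE$ and $\ubd^tE$ are the lower and upper limits of $\log C_r^t(E)/\log(1/r)$ as $r\to0$. The profile $\pkd^tE$ is the infimum of $\sup_i\ubd^tE_i$ over countable covers of $E$ by compact sets $E_i$, and $\hdd^tE=\min\{t,\hdd E\}$.

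Let $\dim$ stand for any of these four dimensions and $\dim^t$ for its profile. Always $\dim^tE\le t$. Theorems 1.1--1.3 of \cite{Fa} say that $\dim\pi_VE\le\dim^mE$ for every $V$, with equality almost everywhere, and that each of the inequalities
\begin{equation}\label{classical}
\dim\pi_VE\ \ge\ \dim^{m-\gamma}E,\qquad \dim\pi_VE\ \ge\ \dim^{m+\gamma}E-\gamma
\end{equation}
holds outside a set of $V$ of Hausdorff dimension at most $m(n-m)-\gamma$. For Hausdorff dimension these estimates come from \cite{Kau,Mat,Fa1}.

The estimates \eqref{classical} make no use of the profiles between $m-\gamma$ and $m+\gamma$, and this middle range is where the problem is hard. Following work of Bourgain \cite{Bou} and of Orponen and Shmerkin \cite{OS}, Ren and Wang \cite{RW} proved that for Borel $E\subset\R^2$ and $u\le\min\{\hdd E,1\}$,
\begin{equation}\label{rw}
\hdd\{V:\hdd\pi_VE<u\}\ \le\ \max\{2u-\hdd E,0\}.
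\end{equation}
See \cite{He} for higher dimensions, \cite{OS2} for weaker non-concentration hypotheses and \cite{Fa70} for a survey.

The bound \eqref{rw} is sharp. However, the extremal sets of directions, which go back to \cite{KM}, are of Liouville type and look very different at different scales. It is known that regularity of the set $E$ improves the estimates for its projections \cite{FFS,Orp,Wu}. In this paper $E$ is arbitrary and the regularity is placed on the set of directions. We show that the sharp loss of dimension in the middle range is then quadratic instead of linear.

\subsection{Main results on projections and exceptional directions}

Call a finite Borel measure $\lambda$ on $G(n,m)$ \emph{log-regular of codimension $\gamma$} if for $\lambda$-almost every $V$ there is an \emph{exponent} $A\ge0$ such that
\begin{equation}\label{logreg}
\Big(\log\frac1r\Big)^{-A}\ \le\ \frac{\lambda(B(V,r))}{r^{m(n-m)-\gamma}}\ \le\ \Big(\log\frac1r\Big)^{A}\qquad\text{for all small }r.
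\end{equation}
Ahlfors regular measures satisfy this with every $A>0$. Logarithmic corrections are common for random and dynamically defined measures; the Patterson measure of a geometrically finite group with cusps is one example \cite{SV}. For $0<\gamma<1$ and $m-\gamma\le t\le m+\gamma$ write
$$\Lambda=\Lambda(t)=\frac{(t-m+\gamma)^2}{4\gamma}.$$

\begin{theo}\label{mainA}
Let $\lambda$ be log-regular of codimension $\gamma\in(0,1)$ and let $m-\gamma\le t\le m+\gamma$. Let $E\subset\R^n$ be a non-empty Borel set, bounded in cases $(ii)$ and $(iii)$. Then for $\lambda$-almost all $V$,
\begin{align*}
(i)\quad&\hdd\pi_VE\ \ge\ (1-\Lambda/t)\,\hdd^tE,\\
(ii)\quad&\lbd\pi_VE\ \ge\ (1-\Lambda/t)\,\lbd^tE,\\
(iii)\quad&\ubd\pi_VE\ \ge\ (1-\Lambda/t)\,\ubd^tE,\\
(iv)\quad&\pkd\pi_VE\ \ge\ (1-\Lambda/t)\,\pkd^tE.
\end{align*}
\end{theo}

The endpoints $t=m\mp\gamma$ give the two inequalities \eqref{classical} for $\lambda$-almost all $V$. The factor $1-\Lambda/t$ is best possible in all four parts, for all values of the parameters.

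\begin{theo}\label{mainB}
Let $0<\gamma<1$, $m-\gamma\le t\le m+\gamma$ and $\epsilon>0$. There are a log-regular probability measure $\lambda$ of codimension $\gamma$ and compact sets $E,E'\subset\R^n$ with
$$\hdd^tE=\lbd^tE=t,\qquad\pkd^tE'=\ubd^tE'=t,$$
such that for every $V$ in the support of $\lambda$,
$$\hdd\pi_VE\le\lbd\pi_VE\le t-\Lambda+\epsilon,\qquad\pkd\pi_VE'\le\ubd\pi_VE'\le t-\Lambda+\epsilon.$$
\end{theo}

In the plane the condition $\gamma<1$ just says that $\lambda$ has positive dimension $s=1-\gamma$. If $s<\hdd E=t<2-s$, then \eqref{rw} bounds the loss of dimension by $(t-s)/2$. Theorem \ref{mainA} replaces this by the strictly smaller number $(t-s)^2/4(1-s)$. As $s\to0$ the guaranteed dimension of the projections tends to $t-t^2/4$, compared with $t/2$ from \eqref{rw}. In terms of exceptional sets the result reads as follows.

\begin{cor}\label{exc}
Let $E\subset\R^n$ be a Borel set with $\hdd E=t$, and let $u<\min\{t,m\}$. If the set $\{V:\hdd\pi_VE\le u\}$ is not null for some log-regular measure of codimension $\gamma\in(0,1)$, then
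$$\gamma\ \ge\ \big(\sqrt{t-u}+\sqrt{m-u}\,\big)^2.$$
\end{cor}

In the plane, the number $2u-t$ in \eqref{rw} is thus replaced by $2u-t-2\sqrt{(t-u)(1-u)}$.

The examples in Theorem \ref{mainB} have a large exponent in \eqref{logreg}. The next result shows that some positive power of the logarithm is needed for any loss to occur. It applies in particular to Ahlfors regular measures.

\begin{theo}\label{mainC}
There is $c_n>0$ with the following property. Let $\lambda$ be log-regular of codimension $\gamma\in(0,1)$ with exponent $A<c_n(1-\gamma)$, and let $E$ be as in Theorem \ref{mainA}. Then $\dim\pi_VE=\dim^mE$ for $\lambda$-almost all $V$, for each of the four dimensions.
\end{theo}

We do not determine the critical exponent. Nor do we treat codimensions $\gamma\ge1$, where $\lambda$ may lie on a Schubert variety.

Here is the idea of the proof in the plane. Suppose that a measure branches at scale $2^{-r}$ along the fibres of a projection, and that $\lambda$ branches at scale $2^{-d}$. For most $d$ the measure is nearly a product on rectangles of size $2^{-r}\times2^{-r-d}$, in the coordinates given by either of two directions $2^{-d}$ apart. This forces its projection to be nearly translation invariant at scale $2^{-r-d}$. So the set of scales at which the projection is full contains a sumset, whose size we estimate by Mann's theorem \cite{Mann}.

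The passage from product structure to invariance is in the spirit of the high entropy method of Einsiedler and Katok \cite{EK}. The alternative between atomic and uniform behaviour at each scale is familiar from Hochman's inverse theorem \cite{Hoc}. The closest earlier projection theorems are those of Orponen \cite{Orp} and Wu \cite{Wu}, which also exploit local product structure and nearby directions. None of these results is used below, and neither is \eqref{rw}.

Section \ref{secinfo} proves the relation between scales, and Sections \ref{secproof} and \ref{secpack} deduce the lower bounds. The examples are in Section \ref{secex}.

\section{Information at different scales}\label{secinfo}

\subsection{Coordinates and information}

Put $k=n-m$ and $\kappa=mk$. For an $m\times k$ matrix $\theta$ define $P_\theta:\R^m\times\R^k\to\R^m$ by $P_\theta(x,y)=x+\theta y$. Matrices carry the Euclidean norm of $\R^\kappa$, balls are closed, and logarithms are to base $2$. In this section implied constants depend only on $n$.

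Let $\lambda$ be any Borel probability measure on $\R^\kappa$, and let $\mu$ be a compactly supported probability measure on $\R^n$. Choose independently $\theta$ with law $\lambda$, $X$ with law $\mu$, and $U=(U_1,U_2)$ uniformly in $[0,1]^m\times[0,1]^k$. For integers $r,w\ge0$ define two partitions of $\R^n$:
\begin{itemize}
\item $\cY_r$ records the dyadic cube of side $2^{-r}$ containing $y+U_2$;
\item $\cZ_w$ records the dyadic cube of side $2^{-w}$ containing $P_\theta(x,y)+U_1$.
\end{itemize}
Write $\cA(X)$ for the atom of a partition $\cA$ that contains $X$, and set
$$\iota(\cA\,|\,\cC)=-\log\frac{\mu((\cA\vee\cC)(X))}{\mu(\cC(X))},\qquad e(r,w)=-\log\mu\big((\cY_r\vee\cZ_w)(X)\big).$$
We need two standard pointwise forms of entropy inequalities.

\begin{lem}\label{pointwise}
Let $\cA,\cB,\cC$ be countable Borel partitions and let $x>0$.

{\rm(a)} With $\mu$-probability at least $1-2^{-x}$ we have $\iota(\cA\,|\,\cB\vee\cC)\le\iota(\cA\,|\,\cC)+x$.

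{\rm(b)} If each atom of $\cC$ meets at most $M$ atoms of $\cA$, then with $\mu$-probability at least $1-2^{-x}$ we have $\iota(\cA\,|\,\cC)\le\log M+x$.
\end{lem}
\begin{proof}
Summing over atoms shows that $2^{\iota(\cA|\cB\vee\cC)-\iota(\cA|\cC)}$ has mean at most $1$, and that in (b) $2^{\iota(\cA|\cC)}$ has mean at most $M$. Apply Markov's inequality.
\end{proof}

Fix integers $0\le u\le N$. For an interval $I=[r,r']$ with integer endpoints let
\begin{equation}\label{ac}
a(I)=\frac{e(r',N)-e(r,N)}{r'-r}\ \ge0,\qquad c(I)=m-\frac{e(u,r')-e(u,r)}{r'-r}\ \le m.
\end{equation}
Thus $a(I)$ is the dimension of the fibre through $X$ at the scales in $I$, and $c(I)$ is the amount by which the projection falls short of full dimension at those scales. If $I$ is cut into equal parts, each quantity is the average of its values on the parts.

Given a positive integer $L$, call the intervals $I_p=[pL,(p+1)L]$ \emph{$L$-blocks}. The shortfall of $\lambda$ on $I_l$ is
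$$b(l)=\kappa-\frac1L\log\frac{\lambda(B(\theta,2^{-lL}))}{\lambda(B(\theta,2^{-(l+1)L}))}.$$
Given $0<\eta<1$, round these quantities to the integers
$$\hat a(p)=\lceil a(I_p)-\eta\rceil,\qquad\hat c(q)=\max\{0,\lceil c(I_q)-\eta\rceil\},\qquad\hat b(l)=\lfloor b(l)+\eta\rfloor.$$
Consider pairs $(p,l)$ with $pL\ge u$, $l\ge2$ and $(p+l-1)L\le N$. Call such a pair \emph{bad} unless $\hat a(p)\le k$ and
\begin{equation}\label{law}
\hat a(p)\,\hat c(q)\ \le\ \hat b(l)\qquad\text{for }q=p+l-1\text{ and for }q=p+l-2.
\end{equation}

\begin{prop}\label{fewbad}
There is an integer $K_1=K_1(n)$ such that the following holds when $L$ is large in terms of $n$ and $\eta$. For all $\lambda,\mu,N,u,p$ and all $D\ge2^{K_1L}$, the expected number of $l<D$ for which $(p,l)$ is bad is at most $2^{-\eta L/5m}D$.
\end{prop}

The rest of this section proves the proposition.

\subsection{Independence in two directions gives invariance}

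Set
$$K=m(k+2)+5,\quad K'=20mK,\quad T=2^{(K-1)L},\quad M=2^{(mK+1)L},\quad h=2^{-K'L}.$$
Then $hM^7T\to0$ as $L\to\infty$. Fix a pair $(p,l)$ as above with $l\ge K$, and put $w=(p+l)L$. Let
$$Q=\cY_{pL}(X),\qquad R=Q\cap\cZ_{w-KL}(X),$$
and let $\mu_R$ be $\mu$ conditioned on $R$. Say that $\theta$ is \emph{good} for $(X,U)$ if:
\begin{itemize}
\item[(G1)] $P_\theta X+U_1$ is at distance at least $2^{-w}T$ from the boundary of its dyadic cube of side $2^{KL-w}$;
\item[(G2)] $\mu(Q\cap\cZ_w(X))\ge\mu(R)/M>0$;
\item[(G3)] $\sum_{\sigma,\xi}|\mu_R(\sigma\cap\xi)-\mu_R(\sigma)\mu_R(\xi)|\le h^{k+2}$, the sum being over $\sigma\in\cY_{(p+K')L}$ and $\xi\in\cZ_{w+K'L}$.
\end{itemize}

Condition (G1) fails with probability $O(2^{-L})$ because $U_1$ is uniform, and so does (G2) by Lemma \ref{pointwise}(b). For (G3), let $H_l$ be the expectation of $\iota(\cY_{(p+K')L}\,|\,\cY_{pL}\vee\cZ_{(p+l)L})$. This is an averaged conditional entropy, so it is non-increasing in $l$ and lies in $[0,kK'L]$. The mutual information under $\mu_R$ of the two partitions in (G3) has expectation $H_{l-K}-H_{l+K'}$. By the inequalities of Pinsker and Markov,
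\begin{equation}\label{notgood}
\mathbb P(\theta\text{ is not good})=O\big(2^{-L}+h^{-2k-4}(H_{l-K}-H_{l+K'})\big).
\end{equation}

Now fix $X$, $U$ and a good $\theta$. Call an atom $\sigma\subset Q$ of $\cY_{(p+K')L}$ \emph{heavy} if $\mu_R(\sigma)\ge h^{k+1}$. Each $\sigma$ is the product of $\R^m$ with a cube in $\R^k$. Let $y_\sigma$ be the centre of that cube, and put $v_\sigma=2^{pL}(y_\sigma-Y)$, where $Y$ is the $\R^k$-component of $X$. A \emph{step} is a vector
$$\tau=\Delta(v_\sigma-v_{\tilde\sigma})\in\R^m,$$
where $\sigma,\tilde\sigma$ are heavy, $|\Delta|\le1$, and $\theta+2^{-lL}\Delta$ is good for $(X,U)$. Steps have length at most $\sqrt k$, and the negative of a step is a step.

Let $g\in\{1,2^L\}$. Take a $1$-Lipschitz function $\chi:\R^m\to[0,1]$ which equals $1$ on $B(0,\sqrt m\,g)$ and vanishes outside $B(0,2\sqrt m\,g)$, and define
$$F(z)=\int_Q\chi\big(2^wP_\theta(X'-X)-z\big)\,d\mu(X').$$

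\begin{lem}\label{invariance}
If $L$ is large and $z$ is a sum of at most $2^{(K-2)L}$ steps, then $F(z)\ge\frac12F(0)$.
\end{lem}
\begin{proof}
Let $F_\sigma$ be the same integral taken over $\sigma$, and put $\rho_\sigma=\mu_R(\sigma)$. For $|z|\le T/2$ the integrand vanishes on $Q\setminus R$ by (G1), and it varies by $O(h)$ on each atom $\xi$ in (G3). Hence
\begin{equation}\label{indep}
F_\sigma(z)=\rho_\sigma F(z)+O\big((h\rho_\sigma+h^{k+2})\mu(R)\big)\qquad(|z|\le T/2).
\end{equation}
Let $\theta'=\theta+2^{-lL}\Delta$ be good, with $|\Delta|\le1$. Define $R',F',F'_\sigma,\rho'_\sigma$ using $\theta'$ in place of $\theta$; these also satisfy \eqref{indep}. For $X'\in\sigma$,
$$2^wP_{\theta'}(X'-X)=2^wP_\theta(X'-X)+\Delta v_\sigma+O(h).$$
So, for $|z|\le T/2$, the integrands of both $F(z)$ and $F'(z)$ vanish on $Q\setminus(R\cap R')$. Moreover
\begin{equation}\label{shear}
F'_\sigma(z+\Delta v_\sigma)=F_\sigma(z)+O(h\rho_\sigma\mu(R))\qquad(|z|\le T/3).
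\end{equation}

Multiply $\mu$ by a constant so that $F(0)=1$. By (G2) we have $\mu(R)\le M$, and so $F,F'\le M$ on $B(0,T/2)$. By (G2) for $\theta'$,
$$1=F(0)\le\mu(R')\le MF'(0)\le M^2.$$
Let $\sigma$ be heavy and put $\omega_\sigma=\rho'_\sigma/\rho_\sigma$. Combining \eqref{shear} with the two instances of \eqref{indep} and dividing by $\rho_\sigma$ gives
$$F(z)=\omega_\sigma F'(z+\Delta v_\sigma)+O\big((1+\omega_\sigma)hM^2\big)\qquad(|z|\le T/3).$$
Taking $z=-\Delta v_\sigma$ shows that $\omega_\sigma=O(M^2)$, so the error is $O(hM^4)$. Taking $z=0$ then shows that $\omega_\sigma\ge1/(2M)$. Now use this relation for two heavy atoms and eliminate $F'$. For the step $\tau=\Delta(v_\sigma-v_{\tilde\sigma})$ and $\omega=\omega_{\tilde\sigma}/\omega_\sigma$ we obtain
\begin{equation}\label{multiplier}
F(z\pm\tau)=\omega^{\pm1}F(z)+O(hM^7)\qquad(|z|\le T/4).
\end{equation}

Replacing $\tau$ by $-\tau$ if necessary, suppose that $\omega\ge1$. Iterating \eqref{multiplier} $i=\lfloor T/(4\sqrt k)\rfloor$ times gives
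$$M\ge F(i\tau)\ge\omega^i\big(1-O(ihM^7)\big)\ge\tfrac12\omega^i,$$
so $\log\omega=O(L/T)$. Therefore every step $\tau$ satisfies
$$F(z+\tau)\ge\big(1-O(L/T)\big)F(z)-O(hM^7)\qquad(|z|\le T/4).$$
Applying this at most $2^{-L}T$ times, starting from $z=0$, proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{fewbad}}

Keep the notation above and put $\eta'=\eta/4m$. We first show that, outside an event of probability $O(2^{-\eta'L})$, the following four statements hold whenever $\theta$ is good. Here $q$ takes the two values in \eqref{law}, and planes are affine.
\begin{itemize}
\item[(a)] If $0\le i\le k$ and $a(I_p)>i+\eta$, then the vectors $v_\sigma$ with $\sigma$ heavy do not all lie within $2^{-L}$ of an $i$-plane.
\item[(b)] If $0\le i\le\kappa$ and $b(l)<\kappa-i-\eta$, then the matrices $\Delta$ with $|\Delta|\le1$ and $\theta+2^{-lL}\Delta$ good do not all lie within $2^{-L}$ of an $i$-plane.
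\item[(c)] $P_\theta X+U_1$ is at distance at least $2^{-(q+\eta')L}$ from the boundary of its dyadic cube of side $2^{-qL}$.
\item[(d)] $c(I_q)\le m-L^{-1}\iota(\cZ_{(q+1)L}\,|\,\cY_{pL}\vee\cZ_{qL})+\eta/2$.
\end{itemize}
Statement (c) follows from the uniformity of $U_1$. Statement (d) follows from Lemma \ref{pointwise}(a), because $u\le pL$.

For (a), since $w-KL\le N$, Lemma \ref{pointwise}(a) lets us assume that
$$\mu_R(\cY_{(p+1)L}(X))\le2^{-(a(I_p)-\eta/2)L}.$$
Condition on $\theta$, $U$ and $R$. This determines the heavy atoms, and determines the $v_\sigma$ up to a common translation. The point $X$ lies in a heavy atom except with probability at most $h$. If the heavy $v_\sigma$ lie within $2^{-L}$ of an $i$-plane, the heavy atoms are contained in $O(2^{iL})$ atoms of $\cY_{(p+1)L}$. Those among them of $\mu_R$-measure less than $2^{-(i+\eta/2)L}$ have total measure $O(2^{-\eta L/2})$. This proves (a).

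For (b), condition on $X$ and $U$, and partition $\R^\kappa$ into cubes of diameter $2^{-lL}$. Suppose that one of these cubes $\Omega$ contains a good $\theta$ violating (b) for a given $i$. Then the good points of $\Omega$ can be covered by $O(2^{iL})$ sets of diameter $2^{-(l+1)L}$. Any of these sets that contains a violating point of $\Omega$ has measure at most $2^{-(i+\eta)L}\lambda(\Omega^*)$, where $\Omega^*$ is the $2^{-lL}$-neighbourhood of $\Omega$. The sets $\Omega^*$ have bounded overlap, so the violating points have measure $O(2^{-\eta L})$.

Next suppose that $\theta$ is good and (a)--(d) hold. We claim that $(p,l)$ is not bad. By (a) with $i=k$ we have $\hat a(p)\le k$, and by (b) with $i=\kappa$ we have $\hat b(l)\ge0$. Suppose for a contradiction that $i=\hat a(p)$ and $j=\hat c(q)$ satisfy $ij>\hat b(l)$. Then $1\le i\le k$, $1\le j\le m$, and
$$a(I_p)>i-1+\eta,\qquad c(I_q)>j-1+\eta,\qquad b(l)<ij-\eta.$$

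By (a) we can choose $i$ differences $v_\sigma-v_{\tilde\sigma}$ of heavy vectors, each at distance at least $2^{-L}$ from the span of the earlier ones. Let $S$ be their span. By Cramer's rule, unit vectors of $S$ are combinations of them with coefficients $O(2^{kL})$.

Suppose that all steps were within $2^{-(k+2)L}$ of a subspace $S'\subset\R^m$ of dimension $m-j$. Then every $\Delta$ in (b) would be within $O(2^{-2L})$ of the subspace $\{\Delta:\Delta S\subset S'\}$. This subspace has dimension $\kappa-ij$, contradicting (b). Hence we can choose $m-j+1$ steps, each at distance at least $2^{-(k+2)L}$ from the span of the earlier ones. By Cramer's rule and rounding, every point of their span of norm at most $2^{2L}$ is within $O(1)$ of a sum of $O(2^{(2+m(k+2))L})$ steps. This number is at most $2^{(K-2)L}$.

Take $g=2^{w-(q+1)L}\in\{1,2^L\}$. We obtain at least a constant times $2^{(1-\eta')(m-j+1)L}$ sums $z$ of this kind for which the balls $B(z,2\sqrt m\,g)$ are disjoint and lie in the interior of $B(0,2^{(1-\eta')L}g)$. By (c) and Lemma \ref{invariance},
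$$\mu(Q\cap\cZ_{qL}(X))\ \ge\ \sum_zF(z)\ \ge\ \sum_z\tfrac12\,\mu(Q\cap\cZ_{(q+1)L}(X)).$$
Now (d) gives $c(I_q)\le j-1+m\eta'+\eta/2+O(1/L)<j-1+\eta$, a contradiction. This proves the claim.

Finally we sum over $l$. The last terms in \eqref{notgood} telescope, so the expected number of bad pairs with $l<D$ is at most
$$K+O\big(2^{-\eta'L}D+L\,2^{(2k+4)K'L}\big).$$
Any $K_1\ge(2k+4)K'+1$ gives the proposition. \hfill$\Box$

\section{Proofs of the projection results}\label{secproof}

\subsection{A consequence of Mann's theorem}

We use the finite form of Mann's theorem \cite{Mann}; see also \cite[Chapter I]{HR}. For a set $S$ of non-negative integers write $S(x)=\#(S\cap[1,x])$. The theorem says that if $0\in S\cap S'$, $0<\delta\le1$, and $S(x)+S'(x)\ge\delta x$ for $x=1,\dots,x_0$, then $(S+S')(x_0)\ge\delta x_0$.

In the next lemma, intervals are sets of consecutive integers.

\begin{lem}\label{mann}
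Let $I,I'$ be intervals with $W$ elements each. Let $f:I\to\{0,\dots,n\}$ and $g:I'\to\{0,\dots,n\}$ have means $\bar f,\bar g>\eta$. Let $d$ be an integer-valued function on $I+I'+\{0,1\}$ such that
$$d(x+y)\ge f(x)g(y),\qquad d(x+y+1)\ge f(x)g(y)\qquad(x\in I,\ y\in I').$$
Suppose that $\sum_Jd\le\gamma'\#J+B$ for every subinterval $J$, where $0<\gamma'<1$ and $B\ge1$. If $W/B$ is large in terms of $n,\eta,\gamma'$, then $\bar f+\bar g\le\gamma'+2\eta$.
\end{lem}
\begin{proof}
If both functions take a value at least $2$, then $d$ dominates a translate of $2f$ and a translate of $2g$, so $\bar f+\bar g\le\gamma'+B/W$. By symmetry we may therefore assume that $g\le1$.

The partial sums of $g-(\bar g-\eta)$ along $I'$ start at $0$, end at $\eta W$, and have increments at most $1$. Starting from a place where they are least, we find $y_0$ such that
$$\sum_{y_0\le y<y_0+x}g(y)\ge(\bar g-\eta)x\qquad(1\le x\le\eta W).$$
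In particular $g(y_0)=1$.

Cut $I$ into intervals with between $\eta W/3$ and $\eta W$ elements, choose one on which $f$ has mean at least $\bar f$, and remove its initial zeros. The resulting interval $J$ begins with a point of the support of $f$, has at least $\eta^2W/3n$ elements, and satisfies $\sum_Jf\ge\bar f\,\#J$.

The greatest convex minorant of the counting function of the support of $f$ splits $J$ into consecutive intervals $J_i$ with slopes $0<\delta_1<\delta_2<\cdots\le1$. The support of $f$ has density $\delta_i$ in $J_i$, and density at least $\delta_i$ in each initial segment of $J_i$. In particular it contains $x_i=\min J_i$. Apply Mann's theorem to
$$\{0\}\cup\{x-x_i+1:x\in J_i,\ f(x)>0\}\quad\text{and}\quad\{0\}\cup\{y-y_0+1:y\ge y_0,\ g(y)>0\}.$$
If $z>0$ lies in their sum, then $d(x_i+y_0+z-1)\ge1$. So $d\ge1$ at no fewer than $\min\{1,\delta_i+\bar g-\eta\}\,\#J_i$ points of $J_i+y_0$.

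The $J_i$ for which this minimum is $1$ form an interval, on a translate of which $d\ge1$. That interval therefore has at most $B/(1-\gamma')$ elements. Also $(d(x+y_0)-1)_+\ge(f(x)-1)_+$ for $x\in J$. Adding these estimates,
$$\gamma'\#J+B\ \ge\ \sum_{J+y_0}d\ \ge\ \sum_Jf+(\bar g-\eta)\#J-\frac B{1-\gamma'}.$$
Divide by $\#J$.
\end{proof}

\subsection{An estimate at a single scale}

Let $\gamma$ and $t$ be as in Theorem \ref{mainA}, and put $\beta=\Lambda/t\in[0,1)$. Let $\lambda$ be a probability measure on a bounded subset of $\R^\kappa$. Given $A,A'\ge0$, let $\Theta$ be the set of $\theta$ such that
\begin{equation}\label{reg}
\big|\log\lambda(B(\theta,2^{-d}))+(\kappa-\gamma)d\big|\le A\log(d+2)+A'\qquad(d=0,1,2,\dots).
\end{equation}
For $\theta\in\Theta$ and $0\le l_1<l_2\le D$, telescoping gives
\begin{equation}\label{bsum}
\sum_{l_1\le l<l_2}\hat b(l)\ \le\ (\gamma+\eta)(l_2-l_1)+\frac{2A\log(DL+2)+2A'}L.
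\end{equation}

\begin{prop}\label{single}
For each $\epsilon>0$ there is $c_0>0$ such that, for all large $N$ and uniformly in $\mu$, the probability that $\theta\in\Theta$ and
\begin{equation}\label{fail}
\mu\big((\cY_0\vee\cZ_N)(X)\big)\ >\ 2^{\epsilon N}\Big(\int\phi^t_{2^{-N}}(X-x)\,d\mu(x)\Big)^{1-\beta}
\end{equation}
is at most $2^{-c_0\sqrt{\log N}}$. If $A<(1-\gamma)/4K_1$, the same is true with $t=m$ and with $\beta$ replaced by $0$.
\end{prop}
\begin{proof}
Let
$$e_*=\min_{0\le r\le N}\{e(r,r)+t(N-r)\}.$$
Since $\theta$ is bounded, the atoms of $\cY_r\vee\cZ_r$ have diameter $O(2^{-r})$. So the integral in \eqref{fail} is at least a constant times $2^{-e_*}$. It suffices to show, for small $\eta<1-\gamma$ and outside an event of the stated probability, that
\begin{equation}\label{goal}
e(0,N)\ge(1-\beta)e_*-O(\eta N)\qquad\text{if }\theta\in\Theta,
\end{equation}
where the implied constant depends only on $n$ and $\gamma$.

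\medskip\noindent\emph{Step 1: parameters.} Choose an integer $G\ge2$ with $(\gamma+\eta)G+2AK_1+1<G$. Put
$$J=\lceil\eta^{-2}\rceil,\qquad j_*=\lceil mG/\eta\rceil,\qquad L_j=G^j\big\lceil\sqrt{\log N}\,\big\rceil,\qquad W=L_{j_*}\lceil\log N\rceil.$$
Decreasing $N$ by $o(N)$, we may assume that $JW$ divides $N$. Call the $W$-blocks in $[0,N]$ \emph{windows}. Let $u_i=iN/J$, and let $c_i$ be the function $c$ of \eqref{ac} with $u=u_i$.

For each $u=u_i$, apply Proposition \ref{fewbad} with
$$(L,D)=(L_j,2^{K_1L_j})\quad(0\le j<j_*)\qquad\text{and}\qquad(L,D)=(L_0,N/L_0+2).$$
By Markov's inequality we may assume that in each case there are at most $2^{-\eta L/10m}DN$ bad pairs with $l<D$. Note that $W^22^{-\eta L_0/10m}\to0$, and that this remains true after multiplication by any power of $\log N$. By Lemma \ref{pointwise}(b) we may also assume that $a(I)\le n$ for every window $I$. The events discarded have total probability at most $2^{-c_0\sqrt{\log N}}$. The rest of the argument is deterministic, with $\theta\in\Theta$.

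\medskip\noindent\emph{Step 2: nearby scales.} We show that for each $i$,
\begin{equation}\label{sep}
a(I)\le\eta\ \text{ or }\ c_i(I)\le2\eta\quad\text{for all but $o(N/W)$ windows }I\subset[u_i,N].
\end{equation}
Let $I$ be a window where both inequalities fail. It contains an $L_{j_*}$-block with $c_i>2\eta$. If one of the $G$ sub-blocks of this block has $c_i\le\eta$, then on another sub-block $c_i$ is larger than on the whole block by at least $\eta/G$. Pass to that sub-block and repeat. Since $c_i\le m$, this cannot happen $j_*$ times. So for some $j<j_*$ the window contains $G$ consecutive $L_j$-blocks with $\hat c\ge1$. We then say that $I$ has type $j$. Since $a(I)>\eta$, it also contains an $L_j$-block with $\hat a\ge1$.

Fix $j$, and put $L=L_j$ and $D=2^{K_1L}$. Let $I$ and $I'$ be windows of type $j$, with $I$ to the left of $I'$, lying in a common interval of length $DL/2$. Choose $I_p\subset I$ with $\hat a(p)\ge1$, and let $I_q$ run through the $G$ consecutive blocks in $I'$. By \eqref{bsum} and the choice of $G$, one of the numbers $l=q+1-p$ has $\hat b(l)\le0$. Then $(p,l)$ is bad. Different pairs of windows give different bad pairs.

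If there were $\delta N/W$ windows of type $j$, for a fixed $\delta>0$, the Cauchy--Schwarz inequality would give at least a constant times $\delta^2NDL/W^2$ such pairs of windows. For large $N$ this contradicts Step 1, which proves \eqref{sep}.

\medskip\noindent\emph{Step 3: distant scales.} Now use $L_0$-blocks. Among the pairs of windows $I,I'\subset[u_i,N]$ with $I$ to the left of $I'$, all but $o(N^2/W^2)$ have the following property: neither $(p,q+1-p)$ nor $(p,q+2-p)$ is bad for any $I_p\subset I$ and $I_q\subset I'$. For these pairs apply Lemma \ref{mann} with
$$f(-p)=\hat a(p),\qquad g(q+1)=\hat c(q),\qquad d=\hat b,\qquad\gamma'=\gamma+\eta.$$
A window contains at least $\log N$ blocks, while \eqref{bsum} allows $B$ to be a constant times $\sqrt{\log N}$. So for these pairs
\begin{equation}\label{far}
a(I)>2\eta\ \text{ and }\ c_i(I')>2\eta\quad\Longrightarrow\quad a(I)+c_i(I')\le\gamma+5\eta.
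\end{equation}

Let $\Gamma_i=[u_i,u_{i+1}]$. Let $\tilde\alpha_i$ be the largest number such that $a(I)\ge\tilde\alpha_i$ for a proportion at least $\eta$ of the windows in $\Gamma_i$; if this number is at most $2\eta$, replace it by $0$. Put $\alpha_i=\max_{j\le i}\tilde\alpha_j$ and $\alpha_{-1}=0$. Then
\begin{equation}\label{abound}
a(I)\le\alpha_i+2\eta\quad\text{for all but a proportion $\eta$ of the windows in }\Gamma_i.
\end{equation}
Call $j$ a \emph{record} if $j=0$ or $\alpha_j>\alpha_{j-1}$. Suppose that $j<i$ is a record and $\alpha_{i-1}>0$. Then $\alpha_{i-1}=\tilde\alpha_{j'}$ for some $j\le j'<i$. Using \eqref{far} for $c_j$, with the left-hand window in $\Gamma_{j'}$, gives
\begin{equation}\label{cbound}
c_j(I)\le(\gamma-\alpha_{i-1})_++5\eta\quad\text{for all but $o(N/W)$ windows in }\Gamma_i.
\end{equation}

\medskip\noindent\emph{Step 4: summation.} With sums taken over windows, \eqref{ac} gives the identity
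$$e(0,N)=e(u_j,u_j)+W\sum_{I\subset[u_j,N]}(m-c_j(I))-W\sum_{I\subset[0,u_j]}a(I).$$
It follows that
\begin{align}
e(0,N)&\ge W\sum_I(m-c_0(I)),\label{I0}\\
e(0,N)&\ge e_*+W\sum_{I\subset[u_j,N]}(m-t-c_j(I))-W\sum_{I\subset[0,u_j]}a(I)\qquad(0\le j\le J).\label{Ij}
\end{align}
Define a non-decreasing sequence by
$$v_{-1}=\beta,\qquad v_i=\max\{\beta,\min\{1,\alpha_i/\gamma\}\}\quad(0\le i<J),\qquad v_J=1.$$
Average \eqref{I0}, with weight $\beta$, and the inequalities \eqref{Ij}, with weights $v_j-v_{j-1}$. Since $t\beta=\Lambda$, this gives
$$e(0,N)\ge(1-\beta)e_*+W\sum_I\Psi(I),$$
where for $I\subset\Gamma_i$
\begin{align*}
\Psi(I)&=v_i(m-t)+\Lambda-\tilde c(I)-(1-v_i)a(I),\\
\tilde c(I)&=\beta c_0(I)+\sum_{0\le j\le i}(v_j-v_{j-1})c_j(I).
\end{align*}
Only records contribute to $\tilde c(I)$. Also $\tilde c(I)\le v_im$, so $\Psi(I)\ge-O(1)$ for every window.

Discard the windows that are exceptional in \eqref{sep}, \eqref{abound} or \eqref{cbound}. Discard also the intervals $\Gamma_i$ with $\alpha_i-\alpha_{i-1}>\eta$, of which there are at most $n/\eta$. The total length discarded is $O(\eta N)$. To prove \eqref{goal} it remains to check that $\Psi(I)\ge-O(\eta)$ for each remaining window $I\subset\Gamma_i$. By \eqref{sep}, either $a(I)\le\eta$ or $\tilde c(I)\le2\eta$. Write $v=v_i$.

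Suppose first that $v=\beta$. Then $\Psi(I)=\beta m-\tilde c(I)-(1-\beta)a(I)$, where $\tilde c(I)\le\beta m$ and $a(I)\le\beta\gamma+2\eta$. In either alternative $\Psi(I)\ge-4\eta$.

Suppose next that $v>\beta$. Then $v=\min\{1,\alpha_i/\gamma\}$ and $\alpha_i>2\eta$, so $\alpha_{i-1}>0$. Since $v_i-v_{i-1}\le\eta/\gamma$, the bounds \eqref{cbound} and \eqref{abound} give
$$\tilde c(I)\le\gamma v(1-v)+O(\eta),\qquad(1-v)a(I)\le\gamma v(1-v)+2\eta.$$
One of these two quantities is at most $2\eta$. Therefore
$$\Psi(I)\ \ge\ \Lambda-v(t-m+\gamma)+\gamma v^2-O(\eta)\ =\ \gamma\Big(v-\frac{t-m+\gamma}{2\gamma}\Big)^2-O(\eta).$$
This proves \eqref{goal}.

\medskip\noindent\emph{Step 5: small exponents.} Suppose that $A<(1-\gamma)/4K_1$, and take $\eta$ so small that $\gamma+\eta+4AK_1<1$. This time use the single block length $L=\lfloor(\log N)/2K_1\rfloor$, with $W=L\lceil\log N\rceil$ and $D=N/L+2$, and discard events as in Step 1. By \eqref{bsum}, $\hat b(l)\le0$ for every $l<D$. So, for each $i$, all but $o(N^2/W^2)$ of the pairs of windows considered in Step 3 satisfy $a(I)\le\eta$ or $c_i(I')\le\eta$.

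Let $j$ be the first index with $\tilde\alpha_j>0$, or $j=J$ if there is none. Apart from windows of total length $O(\eta N)$, we then have $a\le2\eta$ on $[0,u_j]$ and $c_j\le\eta$ on $[u_j,N]$. Now \eqref{Ij} with $t=m$ gives $e(0,N)\ge e_*-O(\eta N)$.
\end{proof}

\subsection{Hausdorff and box dimensions}

\noindent\emph{Proof of Theorem \ref{mainA} (i)--(iii).} The map $\theta\mapsto V=(\ker P_\theta)^\perp$ is a smooth chart of $G(n,m)$, and $\pi_VE$ is the image of $P_\theta E$ under a linear isomorphism. After permutations of the coordinates, finitely many bounded open pieces of such charts cover $G(n,m)$. We may therefore take $\lambda$ to be a probability measure on a bounded subset of $\R^\kappa$. By \eqref{logreg}, almost every $\theta$ satisfies \eqref{reg} for some integers $A,A'$. So it is enough to consider $\theta$ in one set $\Theta$.

Let $N_j=\lceil2^{\sqrt j}\rceil$. Then $N_{j+1}/N_j\to1$, and the probabilities in Proposition \ref{single} are summable along $N=N_j$. By monotonicity in $N$, all the lower and upper limits below may be computed along this sequence.

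For (ii) and (iii), let $\mu$ be an energy-minimising measure on $\overline E$ for the kernel $\phi^t_{2^{-N}}$. By \cite[Lemma 2.1]{Fa}, its potential equals $1/C^t_{2^{-N}}(E)$ at $\mu$-almost every point. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\theta\in\Theta$ the conditional probability of \eqref{fail} is at most $\frac12$ for all large $N=N_j$. For such $\theta$ and $N$ there is a value of $U$ for which half of $\mu$ is carried by atoms of $\cY_0\vee\cZ_N$ of measure at most $2^{\epsilon N}C^t_{2^{-N}}(E)^{\beta-1}$.

Only boundedly many atoms of $\cY_0$ meet $\overline E$. So the number of sets of diameter $2^{-N}$ needed to cover $P_\theta E$ is at least a constant times $2^{-\epsilon N}C^t_{2^{-N}}(E)^{1-\beta}$. Take lower and upper limits, and let $\epsilon\to0$ along a sequence.

For (i), let $0<d<\hdd^tE$. By Frostman's lemma there is a probability measure $\mu$, with compact support in $E$, for which $\int|x-x'|^{-d}\,d\mu(x')$ is bounded. The integral in \eqref{fail} is then $O(2^{-Nd})$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $\theta\in\Theta$ there is $U$ such that
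$$\liminf_{N\to\infty}e(0,N)/N\ge(1-\beta)d-\epsilon\qquad\text{for $\mu$-almost all }X.$$
Restrict $\mu$ to an atom of $\cY_0$ of positive measure and project it. The mass distribution principle for dyadic cubes gives $\hdd P_\theta E\ge(1-\beta)d-\epsilon$. Let $d\to\hdd^tE$ and $\epsilon\to0$. \hfill$\Box$

\medskip\noindent\emph{Proof of Corollary \ref{exc}.} If $t<m-\gamma$ or $t>m+\gamma$, then Theorem \ref{mainA}(i) at the corresponding endpoint gives $\hdd\pi_VE\ge\min\{t,m\}$ almost everywhere, contrary to the hypothesis. So $t=m-\gamma+2\gamma v$ with $0\le v\le1$, and the theorem gives $u\ge t-\gamma v^2$. Hence $t-u\le\gamma v^2$ and $m-u\le\gamma(1-v)^2$. Add the square roots. \hfill$\Box$

\section{Packing dimensions}\label{secpack}

We pass from upper box dimension to packing dimension by the localisation argument of \cite[Section 4]{Fa}.

\medskip\noindent\emph{Proof of Theorem \ref{mainA} (iv).} Let $0<d<\pkd^tE$. By \cite[Proposition 4.2]{Fa} there is a non-empty compact set $F\subset E$ such that $\pkd^t(F\cap O)>d$ for each open set $O$ meeting $F$. In particular $\ubd^t(F\cap O)>d$. By part (iii), for $\lambda$-almost all $V$ we have
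$$\ubd\pi_V(F\cap O)\ge(1-\beta)d$$
for all such $O$ in a countable base. Fix such a $V$ and cover $\pi_VF$ by countably many closed sets. By Baire's theorem, the preimage of one of them contains a non-empty set $F\cap O$ with $O$ in the base. That closed set has upper box dimension at least $(1-\beta)d$. Thus $\pkd\pi_VE\ge(1-\beta)d$, and we let $d\to\pkd^tE$. \hfill$\Box$

\medskip\noindent\emph{Proof of Theorem \ref{mainC}.} Take $c_n=1/4K_1$. Passing to a chart preserves the exponent $A$, since multiplicative constants are absorbed by $A'$ in \eqref{reg}. Repeat the proof of Theorem \ref{mainA} using the last assertion of Proposition \ref{single}. This gives $\dim\pi_VE\ge\dim^mE$ for $\lambda$-almost all $V$. The reverse inequality holds for all $V$ by \cite[Theorem 1.1]{Fa}. \hfill$\Box$

\section{Sharpness}\label{secex}

We prove Theorem \ref{mainB} using sets defined by restrictions on binary digits. The digits follow a periodic pattern, with period a large multiple of the logarithm of the number of digits. This is long enough to absorb the carries produced by multiplication. A second, much longer period absorbs the early digits of the direction, which follow different patterns.

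Put $s=1-\gamma$ and $v=(t-m+\gamma)/2\gamma\in[0,1]$. Then
$$\Lambda=\gamma v^2,\qquad\psi:=1-\gamma(1-v)^2=t-\Lambda-(m-1).$$
Let $C>1/\epsilon$ be a power of $2$. Put $N_j=2^{8^j}$ and $\ell_j=C\log N_j$. We use only indices $j$ so large that $\ell_j$ divides $N_{j-1}=N_j^{1/8}$. For a set $S$ of positive integers let
$$\Sigma(S)=\Big\{\sum_{d\in S}x_d2^{-d}:x_d\in\{0,1\}\Big\}.$$
Its natural measure, obtained by taking independent uniform digits, gives mass comparable to $2^{-\#(S\cap[1,d])}$ to each ball of radius $2^{-d}$ centred in $\Sigma(S)$.

\medskip\noindent\emph{The directions.} From each interval $(i\ell_j,(i+1)\ell_j]$ contained in $(N_{j-1},N_j]$, put the first $\lfloor s(i+1)\ell_j\rfloor-\lfloor si\ell_j\rfloor$ integers into a set $\cB$. Then $\#(\cB\cap[1,d])=sd+O(\log d)$. Let $\theta_{11}$ have the natural distribution on $\Sigma(\cB)$, and let the other entries of $\theta$ be independent and uniform in $[0,1]$. The law $\lambda$ of $V=(\ker P_\theta)^\perp$ is log-regular of codimension $\gamma$.

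\medskip\noindent\emph{The patterns.} Fix $j$, and write $N=N_j$, $\ell=\ell_j$ and $H=N^{1/4}$. Call a positive integer $r$ \emph{active} if $(r-1)\bmod H<vH$. Define
\begin{align*}
\cA_j&=\{r:\ r\text{ is active and }(r-1)\bmod\ell<\gamma v\ell\},\\
\cP_j&=\{r:\ r\text{ is active or }(r-1)\bmod\ell<(\gamma v+s)\ell\}.
\end{align*}
As $j\to\infty$, uniformly for $w\ge N^{3/8}$,
\begin{equation}\label{dens}
\#(\cA_j\cap[1,w])=(\Lambda+o(1))w,\qquad\#(\cP_j\cap[1,w])=(\psi+o(1))w.
\end{equation}
The sum of the two densities is $t-m+1<2$. Let $S_j$ be the set of integers in $(N^{3/8},N^{1/2}]$, and put
$$F_j=\Sigma(\cP_j\cap S_j)\times\Sigma(\cA_j\cap S_j)\subset\R^2.$$

\begin{lem}\label{carry}
Let $\vartheta\in\Sigma(\cB)$ and $N^{3/8}\le w\le N$. Then $\{x+\vartheta y:(x,y)\in F_j\}$ can be covered by $2^{(\psi+1/C+o(1))w}$ intervals of length $2^{-w}$.
\end{lem}
\begin{proof}
Multiplying out without carrying gives $x+\vartheta y=\sum_iz_i2^{-i}$, with integers $0\le z_i\le N$. Here $z_i=0$ unless $i\in\cP_j$, or $i=r+d$ with $r\in\cA_j$ and $d\in\cB$.

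Consider such a sum $i=r+d\le w$. If $d\le N^{1/8}$, then $i$ is within $N^{1/8}=o(H)$ of an active integer. Otherwise $(d-1)\bmod\ell<s\ell+1$, so $i$ is within $3$ of an integer $i'$ with $(i'-1)\bmod\ell<(\gamma v+s)\ell$. Hence the indices $i\le w$ at which $z_i$ can be non-zero lie in a fixed set of $(\psi+o(1))w$ integers, made up of at most $(1+o(1))w/\ell$ intervals.

On an interval with $b$ elements, the sum $\sum z_i2^{-i}$ takes at most $N2^b$ values. The terms with $i>w$ contribute at most $N2^{-w}$. Since $N^{w/\ell}=2^{w/C}$, the lemma follows.
\end{proof}

\noindent\emph{Proof of Theorem \ref{mainB}.} Let $\cP=\bigcup_j(\cP_j\cap S_j)$ and $\cA=\bigcup_j(\cA_j\cap S_j)$. Let $S_*$ be the set of positive integers lying in no $S_j$. Define
$$F=\Sigma(\cP\cup S_*)\times\Sigma(\cA\cup S_*),\qquad F'=\Sigma(\cP)\times\Sigma(\cA).$$
Let $E$ be the set of $(x,y)\in\R^m\times\R^k$ such that $(x_1,y_1)\in F$, the other coordinates of $x$ lie in $[0,1]$, and the other coordinates of $y$ vanish. Define $E'$ from $F'$ in the same way. Then $P_\theta E$ lies in the product of $\{x_1+\theta_{11}y_1:(x_1,y_1)\in F\}$ with a bounded subset of $\R^{m-1}$, and similarly for $E'$.

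We first bound the projections. At scale $2^{-w}$ with $w=N_j^{1/2}$, the digits of $F$ before $S_j$ give only $2^{o(w)}$ choices, and those after $S_j$ move a point by $O(2^{-w})$. So Lemma \ref{carry} gives
$$\lbd P_\theta E\le m-1+\psi+1/C<t-\Lambda+\epsilon.$$
For $F'$ the same reasoning applies at every $w\in[N_j^{3/8},N_j]$. For $w\in[N_j,N_{j+1}^{3/8}]$, the set $F'$ is itself covered by $2^{o(w)}$ squares of side $2^{-w}$. Hence $\ubd P_\theta E'<t-\Lambda+\epsilon$.

It remains to compute the profiles. By \eqref{dens}, the natural product measure on $E$ gives mass at most $2^{-(t-o(1))r}$ to each ball of radius $2^{-r}$. So $\hdd E\ge t$. Summing over dyadic annuli, the $\phi^t_{2^{-w}}$-energy of this measure is at most $2^{-(t-o(1))w}$, so $\lbd^tE=t$.

Finally, each non-empty relatively open subset of $E'$ contains, for all large $j$, a translate of the product of $F_j$ with a fixed $(m-1)$-dimensional cube. Put $w=N_j^{1/2}$. By \eqref{dens}, the natural measure on this product gives mass at most $2^{-tr+o(w)}$ to each ball of radius $2^{-r}$ with $0\le r\le w$. Its $\phi^t_{2^{-w}}$-energy is therefore at most $2^{-(t-o(1))w}$. So every such subset of $E'$ has $\ubd^t$ equal to $t$. By Baire's theorem, $\pkd^tE'=\ubd^tE'=t$. \hfill$\Box$

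\end{document}
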